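\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\title[Abnormal minimizers and isometric embeddings]{On abnormal minimizers and isometric embeddings of closed manifolds into Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed nonsingular algebraic submanifold of a Euclidean space, endowed with its intrinsic distance, admits a distance-preserving embedding into a sub-Riemannian Carnot group. In particular, Carnot groups can contain isometric copies of circles. By the same method, a Cayley graph of a nilpotent group need not be strongly shortcut. We also show that $4$ is the smallest step in which a Carnot group can have a closed geodesic, and the smallest in which it can have a non-smooth length-minimizer.
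\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A sub-Riemannian length-minimizer is either normal, that is, the projection of a solution of a smooth Hamiltonian system, or strictly abnormal. Several central problems of the subject ask how differently the two kinds can behave, see \cite[Chapter 10]{Mon} and \cite{Agr}. Carnot groups are the main test case, since they are the tangent cones of equiregular sub-Riemannian manifolds.

Call \emph{geodesic} a locally length-minimizing curve parametrized by arclength. In a Carnot group, normal geodesics obey two strong constraints. Locally, they are analytic. Globally, they leave every compact set, by a theorem of Le Donne and Paddeu \cite{LP}, so that none of them is closed.

For abnormal minimizers, the local constraint has been studied at length. Minimizers are smooth in Carnot groups of step at most $3$ \cite{LLMV,TY}, and in those of rank $2$ and step $4$ \cite{LM}. Barilari, Chitour, Jean, Prandi and Sigalotti \cite{BCJPS} recovered the latter result from the dynamics of the abnormal covector, and proved $C^1$ regularity for all rank $2$ structures of step at most $4$. Non-smooth minimizers were then found in \cite{CJM,RSS}. Cavallucci, Le Donne and Nicolussi Golo \cite{CLN} recently gave one which is not $C^2$ in a Carnot group of rank $2$ and step $5$.

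Much less is known about the global constraint. To our knowledge, the following was open.

\begin{problem}
Can a Carnot group contain a closed geodesic? Can it contain an isometric copy of a circle?
\end{problem}

Throughout the paper \emph{isometric} means distance-preserving, and a circle carries its intrinsic distance. The second question comes from geometric group theory. Hoda \cite{Ho1,Ho2} introduced the strong shortcut property as a weak form of non-positive curvature, and characterized it by the absence of isometric circles in asymptotic cones. The asymptotic cones of nilpotent groups are sub-Finsler Carnot groups \cite{Pan}, and by \cite{LP} such a circle cannot be a normal curve.

\medskip
Both questions have a positive answer, and the circle is a very special case of what can occur. We say that a compact connected smooth submanifold $\Sigma\subset\R^m$, of positive dimension and without boundary, is \emph{algebraic} if, for every $p\in\Sigma$,
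\[
T_p\Sigma=\bigcap\{\ker d_ph \mid h \text{ polynomial},\ h|_\Sigma=0\}.
\]
For instance, a compact component of a regular level set of a polynomial map is algebraic. We denote by $d_\Sigma$ the Riemannian distance of the induced metric.

\begin{theorem}\label{t:main}
For every algebraic submanifold $\Sigma\subset\R^m$ there exist a sub-Riemannian Carnot group $G$ and an analytic embedding $\varphi:\Sigma\to G$ such that
\[
d_G(\varphi(p),\varphi(q))=d_\Sigma(p,q),\qquad\forall\,p,q\in\Sigma.
\]
\end{theorem}

The embeddings of Nash's theorem \cite{Nash} preserve the length of curves, but a closed manifold never embeds into a Euclidean space with its distances. Theorem~\ref{t:main} says that this becomes possible, still in finite dimension and in a group with dilations, once commutativity is given up. Each non-constant minimizing geodesic of $\Sigma$ becomes a strictly abnormal minimizer of $G$: if it were normal, its analytic continuation would be a bounded normal geodesic.

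\begin{corollary}\label{c:examples}
Every compact connected homogeneous Riemannian manifold, in particular every circle, round sphere or flat torus, embeds isometrically into a Carnot group. On every closed connected manifold, the Riemannian metrics with this property are dense in the $C^\infty$ topology.
\end{corollary}

One may wonder whether all smooth metrics are allowed. They are not, so some restriction on $\Sigma$ is needed in Theorem~\ref{t:main}.

\begin{proposition}\label{p:meagre}
On a closed connected manifold of dimension at least $2$, the smooth metrics that embed isometrically into some Carnot group form a meagre set.
\end{proposition}

The step of $G$ in Theorem~\ref{t:main} comes from a compactness argument, and we have no bound on it. If only small distances are to be preserved, we can determine the optimal step. The same construction decides the smoothness of minimizers in step $4$, the only step not covered by the results on Carnot groups recalled above.

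\begin{theorem}\label{t:step}
\begin{enumerate}[label=\rm(\roman*)]
\item In a Carnot group of step at most $3$, every geodesic is analytic, and every geodesic defined on $\R$ is unbounded.
\item Every algebraic submanifold $\Sigma$ admits an embedding into a Carnot group of step $4$ which preserves all sufficiently small distances. In particular, some Carnot groups of step $4$ have closed geodesics.
\item There is a Carnot group of step $4$ containing a length-minimizer, parametrized by arclength, which is not of class $C^2$ at an interior point.
\end{enumerate}
\end{theorem}

Item (i) is a combination of known results, included to show sharpness. Item (iii) shows that the rank assumption in \cite[Proposition 3]{BCJPS} cannot be dropped. The question of $C^1$ regularity is not treated in this paper.

Our last result concerns word metrics. Following \cite{Ho1}, a graph is \emph{strongly shortcut} if, for some $\xi\in(0,1)$, there is a bound on the length $L$ of the closed edge paths in which any two antipodal points are at distance at least $\xi L/2$.

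\begin{theorem}\label{t:group}
There is a finitely generated torsion-free nilpotent group having a Cayley graph, with respect to a finite generating set, which is not strongly shortcut.
\end{theorem}

Cayley graphs that are not strongly shortcut and yet have simply connected asymptotic cones were first found in \cite{CHW}, among snowflake groups. The one above has polynomial growth. We make no claim about the other generating sets of the group.

\medskip
The proofs start from one of the rank $2$, step $4$ curves that occur in the analysis of \cite{BCJPS}: the horizontal lift of the parabola $y=x^2$. It is an abnormal minimizer for short times, because competitors must satisfy $\int(y-x^2)^2dx=0$. We place $\Sigma$ in a vector space by a Veronese map, so that for every polynomial $f$ of bounded degree the pair $(f,f^2)$ becomes a linear projection sending $\Sigma$ into the parabola. To each of finitely many such projections we attach a free group of rank $2$ and finite step. Since the parabola is simply connected, every loop of $\Sigma$ lifts to a loop. On the other hand, the projections jointly cut out $\Sigma$, and this forces short competitors to stay in $\Sigma$.

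The estimate that makes a single parabola rigid goes back to Montgomery \cite{Mon94} and to Liu and Sussmann \cite{LS}. Strictly abnormal minimizers in Carnot groups were first exhibited in \cite{GK}. The idea that raising the step rules out distant competitors appears, for free groups, in \cite{LZ}, and a universality theorem for abnormal curves, without minimality, is proved in \cite{Hak}. In Theorem~\ref{t:step}(iii), the model curve $y=x|x|$ and the use of a calibration truncated at a scale depending on the competitor are taken from \cite{CLN}.

\subsection{Structure of the paper}
Section~\ref{s:prel} fixes the notation, and Section~\ref{s:constr} constructs the groups and the embedding. Section~\ref{s:local} excludes competitors that are close to a geodesic of $\Sigma$, which leads in Section~\ref{s:four} to Theorem~\ref{t:step}. Arbitrary competitors are treated in Section~\ref{s:global}, where we prove Theorem~\ref{t:main}, Corollary~\ref{c:examples} and Proposition~\ref{p:meagre}. Theorem~\ref{t:group} is proved in Section~\ref{s:group}. Two inequalities in one variable are collected in Appendix~\ref{s:app}.

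\section{Notations and preliminary notions}\label{s:prel}

A \emph{Carnot group} of step $s$ is a simply connected Lie group $G$ whose Lie algebra is stratified: $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$, with $[\mathfrak g_1,\mathfrak g_i]=\mathfrak g_{i+1}$ and $\mathfrak g_s\ne0=\mathfrak g_{s+1}$. Its \emph{rank} is $\dim\mathfrak g_1$. The first layer carries a norm, which is Euclidean except in Section~\ref{s:group}.

The abelianization is a homomorphism $G\to\mathfrak g_1$, which we call the \emph{projection}. A Lipschitz curve $\Gamma$ in $G$ is \emph{horizontal} if $\Gamma^{-1}\dot\Gamma\in\mathfrak g_1$ almost everywhere. In that case $\Gamma^{-1}\dot\Gamma=\dot\gamma$, where $\gamma$ is the projection of $\Gamma$, and the length of $\Gamma$ is the length of $\gamma$. The distance $d_G$ is the infimum of the lengths of the horizontal curves joining two points. Dilations multiply $d_G$ by any prescribed positive constant, so we are free to rescale the spaces that we embed. See \cite{ABB} for background.

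Let $\F_N$ be the free Carnot group of rank $2$ and step $N$. We write $X,Y$ for the generators of its Lie algebra $\mathfrak f_N$, and $(x,y)$ for the corresponding coordinates on the first layer. Let $P:\R\to\F_N$ be the horizontal curve with projection $t\mapsto(t,t^2)$ such that $P(0)$ is the identity.

\begin{lemma}\label{l:parabola}
Let $i\ge0$, $k\ge1$ and $i+2k\le N$. The integral of $x^i(y-x^2)^k\,dx$ along the projection of a horizontal curve of $\F_N$ depends only on the endpoints of that curve in $\F_N$. It vanishes if both belong to $P(\R)$.
\end{lemma}

\begin{proof}
The form is the sum of an exact form $\pm x^{i+2k}dx$ and of a form $A(x,y)\,dx$ with $\deg A\le N-1$. The complete vector fields $\partial_x+A\partial_z$ and $\partial_y$ on $\R^3$ generate a nilpotent Lie algebra of step at most $N$. They are therefore the images of $X$ and $Y$ under a right action of $\F_N$ on $\R^3$, and the increment of $z$ along a horizontal curve is determined by its endpoints. For the last assertion, integrate along $P$.
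\end{proof}

\section{Spherical reduction and Veronese embedding}\label{s:constr}

\subsection{Spherical reduction}

\begin{lemma}\label{l:sphere}
Up to rescaling, every algebraic submanifold is analytically isometric to an algebraic submanifold contained in a sphere centered at the origin.
\end{lemma}

\begin{proof}
For $|t|<1$, consider the spherical helix
\[
\kappa(t)=\big(\sqrt{12}\,t,\ 6t-4t^3,\ 4(1-t^2)^{3/2}\big).
\]
Expanding the squares gives $|\kappa|^2=16$ and $|\kappa'|^2=48$. Rescale $\Sigma$ so that it lies in $(-1,1)^m$. The map $p\mapsto(\kappa(p_1),\dots,\kappa(p_m))$ embeds $\Sigma$ into a sphere of $\R^{3m}$ and multiplies lengths by $\sqrt{48}$. Write the coordinates of $\R^{3m}$ as $(\sqrt{12}\,p_i,a_i,b_i)$. The image satisfies the equations of $\Sigma$ in the variables $p_i$, together with $a_i=6p_i-4p_i^3$ and $b_i^2=16(1-p_i^2)^3$. Since $b_i>0$ on the image, the differentials of these equations cut out its tangent spaces.
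\end{proof}

From now on, $\Sigma\subset\R^m$ is algebraic and lies in a sphere centered at the origin.

\subsection{The Veronese embedding}

An \emph{arc} is a smooth injective curve $c:[0,\ell]\to\Sigma$ with unit speed. We allow $\ell=0$, in which case the arc is just a unit tangent vector $\dot c(0)$. A \emph{clock} for $c$ is a polynomial $f$ such that $df(\dot c(t))>0$ for all $t\in[0,\ell]$.

Every arc has a clock: extend its parameter to a smooth function on $\R^m$, and approximate this function by polynomials in the $C^1$ norm. The minimizing geodesics of $\Sigma$, described by their initial vector and their length $\ell\ge0$, form a compact family of arcs, and a clock for one of them is a clock for the nearby ones. We can thus fix an integer $D\ge1$ such that
\begin{enumerate}[label=(D\arabic*)]
\item every minimizing geodesic of $\Sigma$ has a clock of degree at most $D$;
\item the ideal of polynomials vanishing on $\Sigma$ has generators of degree at most $D$.
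\end{enumerate}
Any larger integer has the same properties.

Let $\cP_k$ be the space of polynomials of degree at most $k$ on $\R^m$. Fix $o\in\Sigma$ and define
\[
\iota:\Sigma\to\cP_{2D}^*,\qquad\iota(p)(h)=h(p)-h(o),\qquad V=\operatorname{span}\iota(\Sigma).
\]
The map $\iota$ is an embedding. Every $v\in V$ annihilates the constants and the elements of $\cP_{2D}$ that vanish on $\Sigma$.

Choose an $\mathrm O(m)$-invariant scalar product on $\cP_{2D}^*$. Evaluation at points of the sphere is an equivariant immersion, and $\mathrm O(m)$ is transitive on the unit tangent vectors of the sphere. Hence, after multiplying the scalar product by a constant, $\iota$ preserves the length of tangent vectors. We identify the Riemannian manifold $\Sigma$ with $\iota(\Sigma)\subset V$.

Let $\delta$ be the Euclidean distance from $\Sigma$ in $V$, and $\pi$ the nearest point projection onto $\Sigma$. In a neighborhood of $\Sigma$ the map $\pi$ is smooth, and
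\begin{equation}\label{eq:pi}
\|d\pi\|\le1+C_0\delta
\end{equation}
for some constant $C_0>0$.

Set $E=\{f\in\cP_D\mid f(o)=0\}$. For $f\in E$, the function
\[
Q_f:V\to\R,\qquad Q_f(v)=v(f^2)-v(f)^2,
\]
vanishes on $\Sigma$. Let $\cQ$ be the finite-dimensional space spanned by these functions, and $Z\subset V$ their common zero set. We fix a dense sequence $(f_j)_{j\ge1}$ in $E$ and write $Q_j=Q_{f_j}$.

\begin{lemma}\label{l:Q}
Let $I$ be a finite set such that the $Q_j$, $j\in I$, span $\cQ$. Then $\delta^2\le C\sum_{j\in I}Q_j^2$ in a neighborhood of $\Sigma$. In particular, $\Sigma$ is open in $Z$.
\end{lemma}

\begin{proof}
By compactness, it suffices to show that a vector $v\in V$ annihilated by all the differentials $d_pQ_f$ at a point $p\in\Sigma$ is tangent to $\Sigma$. The assumption reads $v(f^2)=2f(p)v(f)$ for $f\in E$. By polarization, and since $v(1)=0$,
\[
v(fg)=f(p)v(g)+g(p)v(f),\qquad\forall\,f,g\in\cP_D.
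\]
Let $\zeta\in\R^m$ be the vector whose components are the values of $v$ on the coordinate functions. A monomial of degree between $2$ and $2D$ is a product of two monomials of lower degree belonging to $\cP_D$. By induction, $v(h)=d_ph(\zeta)$ for all $h\in\cP_{2D}$. Taking for $h$ the generators in (D2), we get $\zeta\in T_p\Sigma$, and then $v=d_p\iota(\zeta)$.
\end{proof}

\subsection{The groups}

For $J\ge1$ and $N\ge4$, consider in the graded Lie algebra $V\oplus(\mathfrak f_N)^J$, where $V$ is abelian and of degree one, the elements
\[
\hat v=\Big(v,\ \big(v(f_j)X+v(f_j^2)Y\big)_{j=1,\dots,J}\Big),\qquad v\in V.
\]
They have degree one, so the subalgebra that they generate is stratified, with first layer isomorphic to $V$. Let $G_{J,N}\subset V\times(\F_N)^J$ be the corresponding Carnot group. It has step at most $N$. We give its first layer the norm $|\hat v|=|v|$, and the projection is then the $V$-component. Define
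\[
\varphi(p)=\big(\iota(p),P(f_1(p)),\dots,P(f_J(p))\big),\qquad p\in\Sigma.
\]
For a smooth curve $c$ in $\Sigma\subset V$, the left logarithmic derivative of $\varphi\circ c$ is $\widehat{\dot c}$. Since $\varphi(o)$ is the identity and $\Sigma$ is connected, $\varphi$ takes values in $G_{J,N}$. It is an analytic embedding which sends curves of $\Sigma$ to horizontal curves of the same length. Hence
\[
d_{G_{J,N}}(\varphi(p),\varphi(q))\le d_\Sigma(p,q).
\]

If this inequality is strict, there is a horizontal curve from $\varphi(p)$ to $\varphi(q)$, parametrized by arclength, of length $L<d_\Sigma(p,q)$. We call its projection $\gamma:[0,L]\to V$ a \emph{$(J,N)$-shortcut} from $p$ to $q$. Lemma~\ref{l:parabola}, applied in each factor $\F_N$, shows that a $(J,N)$-shortcut satisfies
\begin{equation}\label{eq:moments}
\int_0^L\gamma(f)^i\,Q_f(\gamma)^k\,\dot\gamma(f)\,dt=0
\end{equation}
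for $f\in\{f_1,\dots,f_J\}$, $i\ge0$, $k\ge1$ and $i+2k\le N$. Here $\gamma(f)$ and $\dot\gamma(f)$ are the values on $f$ of the linear forms $\gamma(t)$ and $\dot\gamma(t)$.

\section{Exclusion of shortcuts: preliminary results}\label{s:local}

In this section we use \eqref{eq:moments} only for $(i,k)=(0,2)$, so that step $4$ is enough.

\begin{lemma}\label{l:cube}
Let $c:[0,\ell]\to\Sigma$ be an arc having a clock of degree at most $D$. There exist a finite set $I$, constants $\alpha\in(0,1/4]$ and $C>0$, and a neighborhood $U$ of $\Sigma$ with the following property. Let $\gamma:[0,L]\to U$ be $1$-Lipschitz, with $\gamma(0)\in\Sigma$ and
\begin{equation}\label{eq:square}
\int_0^LQ_j(\gamma)^2\,\dot\gamma(f_j)\,dt=0,\qquad\forall\,j\in I.
\end{equation}
If $\dot\gamma(t)$ is within distance $\alpha$ of the set $\dot c([0,\ell])$ for all $t$ outside a set of measure $\eta$, then
\begin{equation}\label{eq:cube}
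\int_0^L\delta(\gamma)^2\,dt\le C\eta^3.
\end{equation}
\end{lemma}

\begin{proof}
The clocks for $c$ that belong to $E$ form a nonempty open subset $O$ of $E$. The functions $Q_j$ with $f_j\in O$ span $\cQ$. Indeed, if a linear form $\mu$ on $\cQ$ annihilates them, the quadratic form $f\mapsto\mu(Q_f)$ vanishes on $O$, hence on $E$. Choose a finite spanning family $(Q_j)_{j\in I}$ among them.

For $\alpha$ small, $v(f_j)\ge\alpha$ whenever $j\in I$ and $v$ is within distance $\alpha$ of $\dot c([0,\ell])$. Let $U$ be a bounded neighborhood given by Lemma~\ref{l:Q}. Lemma~\ref{l:app}(a) of the appendix, with $u=\gamma(f_j)$ and $w=Q_j(\gamma)$, gives $\int Q_j(\gamma)^2\le C\eta^3$. We conclude by summing over $j\in I$.
\end{proof}

The conclusion remains true if $\alpha$ is decreased. Estimate \eqref{eq:cube} says that leaving $\Sigma$ saves a length of order at most $\eta^{3/2}$. We now show that the deviations of the velocity cost a length of order $\eta$. The endpoints may be conjugate in $\Sigma$, so we calibrate short pieces separately.

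\begin{proposition}\label{p:local}
Let $J_n\to\infty$ and $N_n\ge4$, and let $\gamma_n:[0,L_n]\to V$ be a $(J_n,N_n)$-shortcut from $p_n$ to $q_n$. Neither of the following can occur:
\begin{enumerate}[label=\rm(\alph*)]
\item $d_\Sigma(p_n,q_n)\to0$;
\item $L_n\to\ell>0$ and $\gamma_n$ converges uniformly to a minimizing geodesic $c:[0,\ell]\to\Sigma$, all curves being extended as constants after their final time.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (a) or (b) holds. In case (a) we have $p_n\ne q_n$, and we may assume that the initial unit vector of the minimizing geodesic from $p_n$ to $q_n$ converges. We then let $c$ be the limit vector, seen as an arc of length $\ell=0$. In both cases $\delta_n:=\delta\circ\gamma_n$ tends to $0$ uniformly. Let $I$ and $\alpha$ be given by Lemma~\ref{l:cube} for $c$, and put $K=\dot c([0,\ell])$.

Fix $r>0$ such that $4r$ is smaller than the injectivity radius of $\Sigma$. Fix an integer $k$ with $\ell/k<r$, taking $k=1$ in case (a). Put $t_{n,i}=iL_n/k$ and $z_{n,i}=\pi(\gamma_n(t_{n,i}))$. For $n$ large and $0\le i<k$, we have $0<d_\Sigma(z_{n,i},z_{n,i+1})<r$. Extend the minimizing geodesic from $z_{n,i}$ to $z_{n,i+1}$ backwards by a length $r$, up to a point $o_{n,i}$, and set
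\[
\rho_{n,i}=d_\Sigma(o_{n,i},\pi(\cdot)).
\]
Then $\rho_{n,i}(z_{n,i+1})-\rho_{n,i}(z_{n,i})=d_\Sigma(z_{n,i},z_{n,i+1})$.

Extending $c$ to a complete geodesic, we have $o_{n,i}\to c(i\ell/k-r)$. The distance from this limit point is smooth near $c([i\ell/k,(i+1)\ell/k])$, and its gradient along that piece is $\dot c$. Thus, for $n$ large, the vector
\[
\xi_n(t)=\nabla\rho_{n,i}(\gamma_n(t)),\qquad t\in[t_{n,i},t_{n,i+1}),
\]
is well defined, and its distance from $K$ tends to $0$ uniformly in $t$. By \eqref{eq:pi} and the triangle inequality,
\begin{equation}\label{eq:calib}
|\xi_n|\le1+C_0\delta_n,\qquad\int_0^{L_n}\xi_n\cdot\dot\gamma_n\,dt\ge d_\Sigma(p_n,q_n)>L_n.
\end{equation}

Let $B_n$ be the set of times at which $\dot\gamma_n$ is at distance larger than $\alpha$ from $K$, and let $\eta_n$ be its measure. Since $\dot\gamma_n$ and the elements of $K$ are unit vectors, for $n$ large we have $\xi_n\cdot\dot\gamma_n\le1-\alpha^2/4$ on $B_n$. Hence \eqref{eq:calib} yields
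\[
\frac{\alpha^2}4\,\eta_n<C_0\int_0^{L_n}\delta_n\,dt.
\]
In particular $\eta_n\to0$. For $n$ large, $\gamma_n$ satisfies \eqref{eq:square}. By \eqref{eq:cube} and the Cauchy--Schwarz inequality, we get $\eta_n<C\eta_n^{3/2}$ with $C$ independent of $n$. This strict inequality forces $\eta_n>C^{-2}$, a contradiction.
\end{proof}

\section{The case of step four: proof of Theorem~\ref{t:step}}\label{s:four}

\subsection{Proof of (i)}
Let $\Gamma$ be a geodesic, and consider a non-trivial minimizing piece of it. After translations, the piece starts from the identity at time $0$. Let $\gamma$ be its projection. The values of $\gamma$ span the first layer $\mathfrak h_1$ of a Carnot subgroup $H$, and the piece is a minimizer in $H$. We check, as in \cite{LLMV}, that it is normal in $H$.

Otherwise, the Goh condition \cite{AS,ABB} provides a nonzero $\lambda\in\mathfrak h^*$ such that $\lambda\circ\mathrm{Ad}_{\Gamma(t)}$ annihilates $\mathfrak h_1\oplus\mathfrak h_2$ along the piece. In particular $\lambda$ itself does. For $W\in\mathfrak h_2$ we have $\mathrm{Ad}_{\Gamma(t)}W=W+[\gamma(t),W]$. So $\lambda$ also annihilates $[\mathfrak h_1,\mathfrak h_2]=\mathfrak h_3$, and $\lambda=0$, which is absurd.

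All minimizing pieces are therefore analytic, and so is $\Gamma$. If $\Gamma$ is defined on $\R$, by analyticity it is a complete normal geodesic of $H$. A non-constant normal geodesic of a Carnot group leaves every compact set \cite{LP}. \qed

\subsection{Proof of (ii)}
By Proposition~\ref{p:local}(a), there is an integer $n$ for which no $(n,4)$-shortcut joins two points with $d_\Sigma(p,q)\le1/n$. Then $\varphi:\Sigma\to G_{n,4}$ preserves all distances up to $1/n$. It sends complete geodesics of $\Sigma$ to bounded geodesics, so the step is exactly $4$ by (i). When $\Sigma$ is a circle we obtain a closed geodesic. \qed

\subsection{Proof of (iii)}
Let $\Sigma$ be the flat torus $\{(\cos x,\sin x,\cos y,\sin y)\}$, let $o$ be the point $x=y=0$, and take $D\ge4$. For small $\eps,T>0$, to be fixed later, set
\[
f=\sin x\in E,\qquad R=\sin^2y-\eps^2\sin^4x\in E,\qquad g(x)=\arcsin(\eps\sin^2x).
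\]
Near $o$, the zero set of $R$ in $\Sigma$ is $\{|y|=g(x)\}$. Let $c$ be the curve
\[
y=\operatorname{sign}(x)\,g(x),\qquad|x|\le T,
\]
and let $\ell\le3T$ be its length. Its curvature in $\Sigma$ jumps at $o$, so its arclength parametrization is not $C^2$.

Let $\zeta\in V$ be the unit vector $\partial_x$ at $o$. Apply Lemma~\ref{l:cube} to this arc of length zero, and decrease $\alpha$ so that $v(f)\ge\alpha$ whenever $|v-\zeta|\le\alpha$. Below, $C$ denotes constants independent of $\eps$ and $T$. Let $G$ be defined like $G_{J,4}$, with $J=\max I$, but with one more factor $\F_4$, in which the component of $\hat v$ is $v(f)X+v(R)Y$. We claim that the horizontal lifts of $c$ to $G$ are minimizing. The step of $G$ is then exactly $4$ by (i).

Assume that a horizontal curve with the same endpoints has length $L<\ell$, and let $\gamma$ be its projection, parametrized by arclength. The integrals in \eqref{eq:square}, and the integral $\int\gamma(R)^2\dot\gamma(f)\,dt$, are the same for $\gamma$ and for $c$. This follows from Lemma~\ref{l:parabola}, whose proof also applies to the form $y^2dx$. Hence they all vanish.

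Let $B=\{t\mid|\dot\gamma(t)-\zeta|>\alpha\}$, let $\eta\le3T$ be its measure, and let $(x(t),y(t))$ be the coordinates of $\pi(\gamma(t))$. We have $|R(x,y)-\gamma(R)|\le C\delta(\gamma)$. Lemmas~\ref{l:cube} and~\ref{l:app}(a) give
\begin{equation}\label{eq:R}
\int_0^L\big(\delta(\gamma)^2+R(x,y)^2\big)\,dt\le C\eta^3.
\end{equation}
If $\eta=0$, then $\gamma$ lies in $\{|y|=g(x)\}\subset\Sigma$ and $L\ge\ell$. Thus $\eta>0$. The curve $\gamma$ stays within distance $CT$ of $o$, so $|\dot x-\zeta\cdot\dot\gamma|\le CT$. For $T$ small, it follows that $\dot x\ge1/2$ outside $B$ and $\dot x\le1-\alpha^2/3$ on $B$.

Put $\rho=(\eta/\eps)^{1/3}\ge\eta$. Fix a smooth function $\chi:\R\to[0,1]$ equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Define $\vartheta=\arctan g'$, $\vartheta_\rho(x)=\chi(x/\rho)\vartheta(x)$, and
\[
H(x,y)=\int_0^x(\cos\vartheta_\rho+g'\sin\vartheta_\rho)+\big(|y|-g(x)\big)\sin\vartheta_\rho(x).
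\]
Since $|\vartheta|\le C\eps|x|$, the increment of $H$ between the endpoints of $c$ is
\begin{equation}\label{eq:incr}
\int_{-T}^T\sqrt{1+g'^2}\,\cos(\vartheta-\vartheta_\rho)\,dx\ge\ell-C\eps^2\rho^3.
\end{equation}
Along $\gamma$, on the other hand,
\[
\frac{d}{dt}H(x,y)\le\big(\dot x\cos\vartheta_\rho+|\dot y|\,|\sin\vartheta_\rho|\big)+C\,|\vartheta_\rho'|\,\big||y|-g\big|.
\]
The term in parentheses is at most $1+C_0\delta(\gamma)$ by \eqref{eq:pi}. For $T$ small, it is at most $1-\alpha^2/4$ on $B$. Moreover, $\vartheta_\rho'$ vanishes on $[-\rho,\rho]$ and $|\vartheta_\rho'|\le C\eps$, while
\[
|R|=\big|\sin|y|-\sin g\big|\,(\sin|y|+\sin g)\ge C^{-1}\eps x^2\,\big||y|-g\big|.
\]
The last term in the bound for $dH/dt$ is thus at most $C|R|\,x^{-2}\mathbf 1_{\{|x|>\rho\}}$. By Lemma~\ref{l:app}(b),
\[
\int_0^Lx^{-4}\mathbf 1_{\{|x|>\rho\}}\,dt\le C(\rho^{-3}+\eta\rho^{-4})\le C\rho^{-3}.
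\]
We integrate $dH/dt$, apply the Cauchy--Schwarz inequality together with \eqref{eq:R}, and compare with \eqref{eq:incr}. As $L<\ell$, we find
\[
\frac{\alpha^2}4\,\eta\le C\big(\eps^2\rho^3+L^{1/2}\eta^{3/2}+\rho^{-3/2}\eta^{3/2}\big)\le C\big(\eps+T+\sqrt\eps\big)\eta.
\]
This is impossible if $\eps$ and $T$ are small enough. \qed

\section{The general case: proof of Theorem~\ref{t:main}}\label{s:global}

\subsection{Curves satisfying all the constraints}

\begin{lemma}\label{l:global}
Let $\gamma:[0,L]\to V$ be a Lipschitz curve from $p\in\Sigma$ to $q\in\Sigma$. Assume that \eqref{eq:moments} holds for all $f\in E$, $i\ge0$ and $k\ge1$. Then
\[
d_\Sigma(p,q)\le\int_{\gamma^{-1}(\Sigma)}|\dot\gamma|\,dt.
\]
\end{lemma}

\begin{proof}
Fix $i\ge0$. By assumption,
\[
\int_0^L\psi(Q_f(\gamma))\,\gamma(f)^i\,\dot\gamma(f)\,dt=0
\]
for every polynomial $\psi$ with $\psi(0)=0$. By the Weierstrass theorem, the same holds for every continuous $\psi$ with $\psi(0)=0$. By dominated convergence, it holds for the indicator function of $\R\setminus\{0\}$.

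Let $O=\gamma^{-1}(V\setminus Z)$. For $t\in O$, the quadratic form $f\mapsto Q_f(\gamma(t))$ is nonzero, so it vanishes on a null subset of $E$. By Fubini's theorem, for almost every $f\in E$ the set $\{t\mid Q_f(\gamma(t))\ne0\}$ has full measure in $O$. Therefore
\[
\int_O\frac{d}{dt}\,\gamma(f)^{i+1}\,dt=0
\]
for almost every $f\in E$, and by continuity for every $f\in E$.

Let $\varpi:V\to E^*$ be the restriction map. The powers of linear functions span the polynomials on $E^*$, and polynomials are $C^1$-dense on compact sets. Hence $\int_O\frac d{dt}\Phi(\varpi\gamma)\,dt=0$ for every $\Phi\in C^1(E^*)$, that is,
\begin{equation}\label{eq:boundary}
\Phi(\varpi q)-\Phi(\varpi p)=\int_{\gamma^{-1}(Z)}\frac d{dt}\Phi(\varpi\gamma)\,dt.
\end{equation}

The map $\varpi$ is injective on $Z$. Indeed, $v\in Z$ satisfies $v(1)=0$ and $v(fg)=v(f)v(g)$ for $f,g\in E$, and $\cP_{2D}$ is spanned by $1$, by $E$ and by these products. Moreover, $\varpi$ embeds $\Sigma$, since $E$ contains the coordinate functions up to constants. By Lemma~\ref{l:Q}, the set $Z'=\gamma([0,L])\cap(Z\setminus\Sigma)$ is compact. Thus $\varpi(Z')$ is a compact set disjoint from the compact submanifold $\varpi(\Sigma)$.

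Let $u$ be a smooth $1$-Lipschitz function on $(\Sigma,d_\Sigma)$. Choose $\Phi$ vanishing near $\varpi(Z')$ and such that $\Phi\circ\varpi=u$ on $\Sigma$. For almost every $t\in\gamma^{-1}(\Sigma)$, the vector $\dot\gamma(t)$ is tangent to $\Sigma$. So \eqref{eq:boundary} gives
\[
u(q)-u(p)=\int_{\gamma^{-1}(\Sigma)}du(\dot\gamma)\,dt\le\int_{\gamma^{-1}(\Sigma)}|\dot\gamma|\,dt.
\]
The lemma follows, since $d_\Sigma(p,\cdot)$ is a uniform limit of such functions $u$.
\end{proof}

\subsection{Conclusion of the proof}
We show that $\varphi:\Sigma\to G_{n,n}$ is isometric for some $n$. If not, for every $n\ge4$ there is an $(n,n)$-shortcut $\gamma_n:[0,L_n]\to V$, from $p_n$ to $q_n$ say. The lengths $L_n$ are bounded by the diameter of $\Sigma$. Along a subsequence, $p_n\to p$, $q_n\to q$, $L_n\to\ell\le d_\Sigma(p,q)$, and $\gamma_n$ converges uniformly to a $1$-Lipschitz curve $\gamma:[0,\ell]\to V$ from $p$ to $q$. By Proposition~\ref{p:local}(a), $p\ne q$.

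The derivatives $\dot\gamma_n$ converge to $\dot\gamma$ in the weak-$\star$ topology, so the identities \eqref{eq:moments} pass to the limit. They hold for $\gamma$ with all $i\ge0$, $k\ge1$ and all $f_j$, and by density with all $f\in E$. Lemma~\ref{l:global} gives
\[
\ell\le d_\Sigma(p,q)\le\int_{\gamma^{-1}(\Sigma)}|\dot\gamma|\,dt\le\ell.
\]
Hence $\gamma$ has unit speed, and the closed set $\gamma^{-1}(\Sigma)$ has full measure in $[0,\ell]$, so it is all of $[0,\ell]$. Thus $\gamma$ is a minimizing geodesic of $\Sigma$. This contradicts Proposition~\ref{p:local}(b), and Theorem~\ref{t:main} is proved. \qed

\begin{rmk}
For the unit circle one can take $D=2$, because $\sin t-\frac14\sin2t$ has positive derivative on $[-\pi/2,\pi/2]$. Then $V$ has dimension $8$. So there is an isometric circle in a Carnot group of rank $8$. In suitable linear coordinates, its projection is a translate of $t\mapsto(e^{it},e^{2it},e^{3it},e^{4it})$.
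\end{rmk}

\subsection{Proof of Corollary~\ref{c:examples}}
By Moore's theorem \cite{Moo}, a compact homogeneous Riemannian manifold is isometric to an orbit of a compact group of orthogonal transformations, with the induced metric. Such an orbit is a real algebraic set, because invariant polynomials separate orbits. It has a nonsingular point, so by homogeneity all its points are nonsingular. Thus it is algebraic in our sense.

Let now $(M,g)$ be any closed connected Riemannian manifold. By the Nash--Tognoli theorem \cite[Chapter 14]{BCR}, we may identify the smooth manifold $M$ with a nonsingular real algebraic subset of some $\R^k$. By \cite{Nash}, there is a smooth map $F:M\to\R^l$ that pulls back the Euclidean metric to $g$. Approximate $F$ in the $C^\infty$ topology by the restriction of a polynomial map $\tilde F$. For $\eps>0$, the map $p\mapsto(\eps p,\tilde F(p))$ is an embedding with algebraic image, and the metric it induces is as close to $g$ as we wish. \qed

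\subsection{Proof of Proposition~\ref{p:meagre}}
Let $\F$ be the free Carnot group of rank $r$ and step $s$, identified with its Lie algebra, and let $n=\dim\F$. A Carnot group of rank $r$ and step at most $s$ is the quotient of $\F$ by an ideal $\mathfrak n$, and the distance between the classes of $a,b\in\F$ is
\[
\min\{d_\F(0,z)\mid z\in a^{-1}b+\mathfrak n\}.
\]
This expression makes sense for every linear subspace $\mathfrak n$. It is locally $1/s$-H\"older in $(a,b,\mathfrak n)$, because $d_\F(0,\cdot)$ is proper and locally $1/s$-H\"older.

For $\varrho\in\mathbb N$, let $K_\varrho\subset\R^{k(k-1)/2}$ be the compact set of arrays of pairwise values obtained from $k$ points in the closed ball of radius $\varrho$ about $0$ in $\F$, and from any $\mathfrak n$. Its Hausdorff dimension is at most $s(kn+n^2)$. We fix $k$, depending only on $r$ and $s$, so large that $K_\varrho$ has empty interior.

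Let $A_{r,s,\varrho}$ be the closed set of metrics for which the array of distances of every $k$-tuple belongs to $K_\varrho$. These countably many sets cover all embeddable metrics, so it suffices to show that they have empty interior.

Given a metric $g$, choose $k$ points in a small strongly convex ball, no three of them on a common geodesic of this ball. Each of the $k(k-1)/2$ segments joining them has a point that lies on no other. Take nonnegative bump functions $b_{ij}$ supported near these points, and consider the metrics $(1+\sum t_{ij}b_{ij})g$. The array of distances is a smooth function of $(t_{ij})$ near $0$. Its differential at $0$ is diagonal with positive entries. Its values thus fill an open set, and $g$ is not an interior point of $A_{r,s,\varrho}$. \qed

\section{Proof of Theorem~\ref{t:group}}\label{s:group}

We need an isometric circle for a polyhedral norm. Let $\Sigma$ be the unit circle of $\R^2$ and $o=(1,0)$. Fix finitely many arcs of length $3\pi/2$, positively oriented, such that every interval of $\Sigma$ of length at most $5\pi/4$ lies in the interior of one of them. Take $D$ so large that they all have clocks of degree at most $D$, and choose the $f_j$ with rational coefficients. The subspace $V\subset\cP_{2D}^*$ is rational, and so are the Lie algebras of the groups $G_{J,N}$. Let $\alpha$ be the least of the constants given by Lemma~\ref{l:cube} for our arcs. Let $c:\R\to\Sigma\subset V$ be the positive parametrization by Euclidean arclength.

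Fix $\eps>0$ with $\sqrt{3\eps}\le\alpha^2/8$. Choose a finite symmetric set $S$ of rational vectors of $V$ whose convex hull is the unit ball of a norm satisfying
\[
|v|\le\|v\|\le(1+\eps)|v|.
\]
In this section, lengths, shortcuts and the distances $d_\Sigma$ and $d_G$ refer to $\|\cdot\|$, while $\delta$ and $\pi$ remain Euclidean. The space $(\Sigma,d_\Sigma)$ is still a circle.

\begin{proposition}\label{p:finsler}
For some $n$, the map $\varphi:\Sigma\to G_{n,n}$ is isometric with respect to the distances defined by $\|\cdot\|$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of $(n,n)$-shortcuts $\gamma_n:[0,L_n]\to V$, with $\|\dot\gamma_n\|=1$. The proof of Lemma~\ref{l:global} applies without change to $\|\cdot\|$. As in Section~\ref{s:global}, a subsequence converges uniformly to a shortest path of $\Sigma$, possibly constant. This path has Euclidean length at most $(1+\eps)\pi$, so it lies in the interior of one of the chosen arcs.

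For $n$ large, write $\gamma_n=c(u_n)+\nu_n$, where $c(u_n)=\pi(\gamma_n)$ belongs to that arc and $u_n$ is continuous. The function $\nu_n$ vanishes at both endpoints and tends to $0$ uniformly. Reversing $\gamma_n$ if needed, we assume that $u_n(0)<u_n(L_n)$. Let
\[
B_n=\{t\mid|\dot\gamma_n-c'(u_n)|>\alpha\},
\]
and let $\eta_n$ be its measure. For $n$ large we have $|\dot u_n|\le2$, and $\dot u_n\ge1/2$ outside $B_n$. Lemma~\ref{l:cube} gives $\int|\nu_n|^2\le C\eta_n^3$. In particular $\eta_n>0$, because a shortcut cannot lie in $\Sigma$.

The norm is a maximum of finitely many linear forms, and $c$ is analytic. So there is a periodic function $\xi:\R\to V$, piecewise constant with finitely many jumps per period, such that
\[
\xi(u)\cdot v\le\|v\|\quad\forall\,v\in V,\qquad\xi(u)\cdot c'(u)=\|c'(u)\|.
\]
Then $|\xi|\le1+\eps$ and $\xi\cdot c'\ge1$, whence $|\xi-c'|\le\sqrt{3\eps}$. Let $\xi_\tau(u)$ be the average of $\xi$ over $[u-\tau,u+\tau]$. For $\tau$ smaller than some fixed $\tau_0$, we have $|\xi_\tau-c'|\le\alpha^2/4$. Hence $\xi_\tau(u_n)\cdot\dot\gamma_n$ is at most $1$ everywhere, and at most $1-\alpha^2/4$ on $B_n$. Moreover,
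\[
|\xi_\tau'|\le C/\tau,\qquad0\le\|c'\|-\xi_\tau\cdot c'\le C\tau,
\]
and both quantities vanish at distance larger than $\tau$ from the jumps of $\xi$. An integration by parts gives
\begin{align*}
L_n-\frac{\alpha^2}4\eta_n&\ge\int_0^{L_n}\xi_\tau(u_n)\cdot\dot\gamma_n\,dt
=\int_{u_n(0)}^{u_n(L_n)}\xi_\tau\cdot c'\,du-\int_0^{L_n}\dot u_n\,\xi_\tau'(u_n)\cdot\nu_n\,dt\\
&\ge d_\Sigma(\gamma_n(0),\gamma_n(L_n))-C\tau^2-2\int_0^{L_n}|\xi_\tau'(u_n)|\,|\nu_n|\,dt.
\end{align*}
Since $\gamma_n$ is a shortcut, we obtain
\begin{equation}\label{eq:finsler}
\eta_n\le C\tau^2+C\int_0^{L_n}|\xi_\tau'(u_n)|\,|\nu_n|\,dt,\qquad0<\tau<\tau_0.
\end{equation}
Letting $n\to\infty$ and then $\tau\to0$, we see that $\eta_n\to0$. We may thus take $\tau=\eta_n^{2/3}$. By Lemma~\ref{l:app}(b),
\[
\int_0^{L_n}|\xi_\tau'(u_n)|^2\,dt\le C(\tau^{-1}+\eta_n\tau^{-2})\le C\eta_n^{-2/3}.
\]
Now \eqref{eq:finsler} and the Cauchy--Schwarz inequality give $\eta_n\le C\eta_n^{4/3}+C\eta_n^{7/6}$. This is incompatible with $0<\eta_n\to0$.
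\end{proof}

Let $G=G_{n,n}$ be given by Proposition~\ref{p:finsler}, and let $\Lambda$ be the subgroup generated by the elements $\exp\hat v$, $v\in S$. These are rational points of $G$ whose projections span the first layer, so $\Lambda$ is a cocompact lattice in $G$. By Pansu's theorem \cite{Pan}, its word metric divided by $\lambda$ converges as $\lambda\to\infty$, in the pointed Gromov--Hausdorff sense, to $G$ with the norm whose unit ball is the convex hull of the projected generators. This norm is $\|\cdot\|$.

Let $\ell$ be the length of the circle $\varphi(\Sigma)$, and take $k$ equally spaced points on it. For $\lambda$ large, there are $k$ elements of $\Lambda$ whose mutual distances are $\lambda$ times those of these points, up to $o(\lambda)$. Join consecutive ones by shortest edge paths. The resulting closed path has length $\lambda\ell+o(\lambda)$, and any two of its antipodal points are at distance at least
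\[
\lambda\ell\Big(\frac12-\frac4k\Big)-o(\lambda).
\]
As $k$ and $\lambda$ can be arbitrarily large, the Cayley graph is not strongly shortcut. \qed

\appendix

\section{Two elementary inequalities}\label{s:app}

The first inequality below is a form of the estimate used in \cite{Mon94,LS}.

\begin{lemma}\label{l:app}
Let $\alpha,K>0$, and let $u:[0,L]\to\R$ be a $K$-Lipschitz function such that $\dot u\ge\alpha$ outside a set of measure $\eta$. There is a constant $C$, depending only on $\alpha$ and $K$, for which the following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item If $w$ is $K$-Lipschitz, $w(0)=0$ and $\int_0^Lw^2\dot u\,dt=0$, then $\int_0^Lw^2\,dt\le C\eta^3$.
\item If $h\ge0$ is a bounded Borel function on $\R$, then
\[
\int_0^Lh(u)\,dt\le C\Big(\int_{u([0,L])}h+\eta\sup h\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For every bounded measurable function $\theta\ge0$ on $[0,L]$,
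\[
\alpha\int_0^L\theta\,dt\le\int_0^L\theta\,\dot u\,dt+(\alpha+K)\,\eta\sup\theta.
\]
The choice $\theta=h\circ u$ proves (b), because $\int_0^Lh(u)\dot u\,dt=\int_{u(0)}^{u(L)}h$.

For (a), let $\mu=\max|w|$. The choice $\theta=w^2$ gives $\int w^2\le C\eta\mu^2$. Since $w$ is $K$-Lipschitz and starts from $0$, we also have $\int w^2\ge\mu^3/(3K)$. Hence $\mu\le C\eta$, and $\int w^2\le C\eta^3$.
\end{proof}

\end{document}
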